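\documentclass[oneside,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Stochastic NLS with a persistent noise]{Scattering for stochastic nonlinear Schr\"odinger equations with a persistent noise: trapping potentials and the energy critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonlinear Schr\"odinger equations on $\R^3$ with a conservative multiplicative noise that is localized in space, has arbitrary strength, and does not decay in time. We show that the noise destroys bound states. For the defocusing cubic equation in any Schwartz potential of fluctuating depth, every $H^1$ solution has bounded energy and scatters to a free wave almost surely, however weak the fluctuation. A similar result holds for radial solutions with a saturated, possibly focusing, nonlinearity. Without a potential, we prove almost sure scattering for all defocusing powers from the mass critical to the energy critical one.
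\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main results}
This article concerns the behavior as $t\to\infty$ of solutions to
\begin{equation}\label{eq:snls}
\begin{cases}
du=i\big(\Delta u-Qu-F(u)\big)\,dt-iVu\,dB_t-\frac12V^2u\,dt,\\
u(0)=u_0\in L^\infty_\omega H^1_x(\R^3).
\end{cases}
\end{equation}
Here $Q$ and $V$ are real Schwartz functions, $B_t$ is a Brownian motion for a filtration $(\mathcal F_t)$, $u_0$ is $\mathcal F_0$-measurable, and $F(u)=f(|u|^2)u$ with $f$ real. This is the It\^o form of $i\partial_tu+\Delta u=Qu+F(u)+Vu\circ\dot B$. The noise carries no small parameter and no decaying factor in time.

For $Q=0$ and the mass critical nonlinearity, Fan and Zhao \cite{FZ} proved scattering when the noise is multiplied by $\jb{t}^{-\epsilon}$. They asked what happens without this factor, and Fan, Xu and Zhao \cite{FXZ} answered this for small noise. Fan and Zhao also asked for almost sure scattering in other models, where one needs the energy and the energy is not conserved.

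In these works scattering is inherited from the deterministic equation. A further question arises when that equation does not scatter. Standing waves exist if $-\Delta+Q$ has a negative eigenvalue \cite{RW}, and for focusing nonlinearities such as $f(s)=-s/(1+s)$ even if $Q=0$ \cite{BL}. Since the noise conserves the mass, there is no damping to remove them, and one may ask whether any part of a solution stays trapped forever.

We address these questions in three settings.
\begin{itemize}
\item[(A)] \emph{Trapping potentials.} $F(u)=|u|^{p-1}u$ with $\frac73\le p\le3$, and $\nabla V\ne0$ almost everywhere on the set $\{x\cdot\nabla Q>0\}$.
\item[(B)] \emph{Powers up to the energy critical one.} $F(u)=|u|^{p-1}u$ with $\frac73\le p\le5$, $Q=0$, and $V$ is arbitrary.
\item[(C)] \emph{Saturated nonlinearities of any sign.} $f\in C^2([0,\infty))$, $f(0)=0$, and $|f^{(k)}(s)|\lesssim\jb{s}^{-k}$ for $k=0,1,2$. The functions $Q,V,u_0$ are radial, and $\nabla V\neq0$ almost everywhere.
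\end{itemize}

\begin{theorem}\label{thm:main}
Assume (A), (B) or (C), and let $u$ be the global solution to \eqref{eq:snls} with $\|u_0\|_{L^\infty_\omega H^1_x}\le M$. Then
\begin{equation}\label{eq:bound}
\E\sup_{t\ge0}\|u(t)\|_{H^1}^2+\E\int_0^\infty\!\!\int_{\R^3}\Big(\frac{|\nabla u|^2}{\jb{x}^3}+\frac{|u|^2}{\jb{x}^7}+|u|^4\Big)dx\,dt\le C(Q,V,F,M).
\end{equation}
Almost surely, $u\in L^q_tW^{1,r}_x([0,\infty)\times\R^3)$ for every admissible pair $(q,r)$, including $(2,6)$. There is $u^+\in L^2_\omega H^1_x$ such that
\begin{equation}\label{eq:scatter}
\|u(t)-e^{it\Delta}u^+\|_{H^1}\xrightarrow{t\to\infty}0\qquad\text{almost surely and in }L^2_\omega.
\end{equation}
\end{theorem}

In particular $\|u^+\|_{L^2}=\|u_0\|_{L^2}$, so all the mass is radiated. No spectral assumption is made on $-\Delta+Q$. The condition in (A) holds for every $Q$ when $V\not\equiv0$ is real analytic, for instance a small Gaussian. It also holds when $V$ is a nonzero multiple of $Q$. This gives an unconditional statement for the Gross--Pitaevskii equation in a trap of fluctuating depth.

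\begin{corollary}\label{cor:GP}
Let $Q$ be a real Schwartz function and let $\varepsilon\ne0$ be real. For every $u_0\in H^1(\R^3)$, the solution to the Stratonovich equation
\[
i\partial_tu+\Delta u=(1+\varepsilon\dot B_t)\,Q(x)u+|u|^2u
\]
almost surely scatters in $H^1$ to a free wave.
\end{corollary}

The corollary is false for $\varepsilon=0$ whenever $-\Delta+Q$ has a negative eigenvalue. Likewise, in case (C) an arbitrarily weak noise destroys every radial soliton.

Our data are in $H^1$, while \cite{FZ,FXZ} allow $L^2$ data for $p=\frac73$. We do not treat trapping potentials for $3<p\le5$, and we do not know whether $V\not\equiv0$ is enough in (A).

\subsection{Background}
We first recall the deterministic theory without a potential.

\begin{theorem}\label{thm:det}
Let $\frac73\le p\le5$. Every $H^1(\R^3)$ solution to $i\partial_tv+\Delta v=|v|^{p-1}v$ is global, and $\|v\|_{L^q_tW^{1,r}_x(\R\times\R^3)}\le C(A)$ for all admissible $(q,r)$ whenever $\|v(0)\|_{H^1}\le A$.
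\end{theorem}

This is due to Dodson \cite{Dod} for $p=\frac73$, to Ginibre and Velo \cite{GV} for $\frac73<p<5$, and to Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT08} for $p=5$. See \cite{CKSTT04,TVZ} for the uniform bound in the middle range and for persistence of regularity.

When bound states are present, the deterministic dynamics has been described for small data under spectral assumptions; see for example \cite{SW}. For large data one meets the soliton resolution problem. Tao \cite{Tao08} constructed a compact attractor for radial solutions with a potential in dimensions $d\ge11$. Decompositions into a free wave and a weakly localized part are given in \cite{Tao04,LiuS}. Theorem \ref{thm:main} says that in the presence of noise only the free wave remains. The condition in (A) resembles those used when a localized damping counteracts trapping \cite{LaSh}, but our noise adds energy on average.

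For the stochastic equation, global well-posedness in $H^1$ was proved in \cite{dBD03,BRZ} for subcritical powers and in \cite{Zh} for the energy critical one. Scattering in $H^1$ was obtained by Herr, R\"ockner and Zhang \cite{HRZ} and by Zhang \cite{Zh} for noise of finite total quadratic variation. The recent result \cite{LXYZ} for jump noise also assumes finite total intensity. Case (B) removes this assumption for the noise in \eqref{eq:snls}.

For linear equations, the decay of bound states under a Markovian potential goes back to Pillet \cite{Pi}. The work closest to (A) is that of Beceanu and Soffer \cite{BS}. They prove Strichartz estimates for such potentials, under a weaker nondegeneracy condition than ours, and deduce bounded mean energy and scattering for a Hartree nonlinearity whose coupling constant is small in terms of the data. The Gross--Pitaevskii equation in a fluctuating harmonic trap was studied by de Bouard and Fukuizumi \cite{dBF07,dBF09}, who follow a standing wave up to times of order $\varepsilon^{-2}$. Heating by a random potential is well known in physics \cite{SOT}, and was proved for linear equations on the torus in \cite{EKS}. We turn it into a proof of scattering for large nonlinear solutions.

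\subsection{Notations}
Constants $C$, and those implicit in $\lesssim$ and $\simeq$, may depend on $Q,V,F,M$. Any other dependence is shown by subscripts. We write $\|\cdot\|_r$ for the $L^r(\R^3)$ norm and $\jb{x}=(1+|x|^2)^{1/2}$. A pair $(q,r)$ is admissible if $\frac2q+\frac3r=\frac32$ and $2\le q\le\infty$.

Fix a smooth radial $\chi$ with $0\le\chi\le1$, $\chi=1$ on $|x|\le1$ and $\chi=0$ on $|x|\ge2$. Let $\chi_R=\chi(\cdot/R)$, and let $P_\lambda$ be the Fourier multiplier with symbol $\chi_\lambda$. We put $\nu=1$ in cases (A) and (B). In case (C) we put $\nu=0$ and $p=3$.

\section{Preliminary}
For a time interval $I$, let
\[
S(I)=L^\infty_tL^2_x\cap L^2_tL^6_x,\qquad N(I)=L^1_tL^2_x+L^{10/7}_{t,x}+L^{8/5}_tL^{4/3}_x+L^2_tL^{6/5}_x .
\]
The $S$ norm controls every admissible norm. The norms of $S^1$ and $N^1$ also include the gradient. We use the dispersive estimate $\|e^{it\Delta}\phi\|_r\lesssim|t|^{-3(\frac12-\frac1r)}\|\phi\|_{r'}$ for $r\ge2$. We also use Burkholder's inequality \cite{Br},
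\[
\E\sup_t\Big\|\int_0^t\beta\,dB_s\Big\|_X^k\lesssim_{k,X}\E\Big(\int_0^\infty\|\beta\|_X^2\,ds\Big)^{k/2},\qquad 2\le k<\infty,
\]
where $\beta$ is progressively measurable and $X$ is a Hilbert space, $L^r_x$, or $L^q_tL^r_x$ with $2\le q,r<\infty$.

\begin{lemma}[Strichartz estimates]\label{lem:str}
If $I$ has left endpoint $a$, then
\begin{gather*}
\Big\|e^{i(t-a)\Delta}\phi+\int_a^te^{i(t-s)\Delta}\alpha\,ds\Big\|_{S(I)}\lesssim\|\phi\|_2+\|\alpha\|_{N(I)},\\
\E\Big\|\int_a^te^{i(t-s)\Delta}\beta\,dB_s\Big\|_{S(I)}^2\lesssim\E\int_I\|\beta\|_2^2\,ds.
\end{gather*}
\end{lemma}

The first estimate is in \cite{KT}. In the second, the $L^\infty_tL^2_x$ bound is Doob's inequality. The $L^2_tL^6_x$ bound is Burkholder's inequality in $X=L^2_tL^6_x$ for the integrand $s\mapsto\one_{t>s}e^{i(t-s)\Delta}\beta(s)$, followed by the first estimate; see \cite{BM}.

Let $W(s)=\int_0^sf$ and $\Pi(s)=2(sf(s)-W(s))$. For a solution $u$ we write
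\[
\rho=|u|^2,\qquad j=2\operatorname{Im}(\bar u\nabla u),\qquad \cE(u)=\int|\nabla u|^2+Q\rho+W(\rho)\,dx .
\]
In cases (A) and (B), $W(\rho)$ and $\Pi(\rho)$ are positive multiples of $|u|^{p+1}$. In case (C), $|W(\rho)|+|\Pi(\rho)|\lesssim\min(\rho,\rho^2)$. In all cases $\|\nabla u\|_2^2\le\cE(u)+C\|u\|_2^2$ and $|F^{(k)}(z)|\lesssim|z|^{p-k}$ for $k\le2$. Thus in cases (A) and (C),
\begin{equation}\label{eq:F}
|F(z)|\lesssim|z|^2+|z|^3,\qquad|F'(z)|\lesssim1+|z|^2,\qquad|F''(z)|\lesssim1+|z|.
\end{equation}

\begin{proposition}[Well-posedness]\label{prop:gwp}
For $a\geq0$ and $\mathcal F_a$-measurable data in $L^\infty_\omega H^1_x$ at time $a$, the equation in \eqref{eq:snls} has a unique adapted solution with paths in $C([a,T];H^1)\cap S^1([a,T])$ for all $T$. Its $L^2$ norm is constant, all moments of $\sup_{[a,T]}\|u\|_{H^1}$ are finite, and
\begin{equation}\label{eq:energy}
d\cE(u)=\|u\nabla V\|_2^2\,dt-\Big(\int\nabla V\cdot j\,dx\Big)dB_t.
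\end{equation}
\end{proposition}

For $Q=0$ and pure powers see \cite{dBD03,BRZ,Zh}. We use other $Q$ and $F$ only in the subcritical cases (A) and (C), where the same proof applies. Indeed, the local theory needs only the boundedness of $Q$ on $H^1$ and the bounds on $F^{(k)}$. Global existence and the moment bounds then follow from \eqref{eq:energy}. By uniqueness, radial symmetry is preserved in case (C).

We have $\partial_t\rho+\dv j=0$. If $\bb(t,x)$ is an adapted vector field which is $C^1$ in time with values in $C^3_b$, then
\begin{equation}\label{eq:mom}
\begin{aligned}
d\int\bb\cdot j={}&\int\Big(\partial_t\bb\cdot j+4\,\partial_l\bb_k\operatorname{Re}(\partial_l\bar u\,\partial_ku)-\rho\,\Delta\dv\bb\\
&\qquad+\Pi(\rho)\dv\bb-2\rho\,\bb\cdot\nabla Q\Big)dx\,dt-2\Big(\int\rho\,\bb\cdot\nabla V\Big)dB_t.
\end{aligned}
\end{equation}
To see this, apply It\^o's formula to $P_\lambda u$, integrate by parts in the terms coming from $\Delta$, and let $\lambda\to\infty$. The limit is justified because, locally in time, $u\in C_tH^1_x\cap L_t^{10/3}W^{1,10/3}_x$ and $F(u)\in L^{10/7}_{t,x}$. The terms quadratic in $V$ cancel, since $j(e^{-i\theta V}u)=j(u)-2\theta\rho\nabla V$ is affine in $\theta$. This cancellation also underlies the stochastic virial identity of \cite{dBD05}.

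Finally, let $\cK(\phi)=\|\nabla\phi\|_2^2+\nu\|\phi\|_{p+1}^{p+1}$. For radial $\phi\in H^1$, integration along rays gives
\begin{equation}\label{eq:radial}
|x|\,|\phi(x)|^2\lesssim\|\nabla\phi\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:coer}
There is $C_0$ such that, if $\|\phi\|_2\le M$ and, in case (C), $\phi$ is radial, then
\[
|\cE(\phi)|+\int|\Pi(|\phi|^2)|\lesssim\cK(\phi)\simeq\cE_+(\phi):=\cE(\phi)+C_0\|\jb{x}^{-1}\phi\|_2^2 .
\]
\end{lemma}

\begin{proof}
In cases (A) and (B) this follows from Hardy's inequality and $|Q|\lesssim\jb{x}^{-2}$. In case (C) we also use
\[
\int\min(|\phi|^2,|\phi|^4)\le\int_{|x|\le r}|\phi|^2+Cr^{-1}\|\nabla\phi\|_2^2,
\]
which follows from \eqref{eq:radial}, with $r$ large and fixed.
\end{proof}

\section{Overview of the proof of Theorem \ref{thm:main}}

\subsection{Quick review}
In \cite{FZ,FXZ} the conserved mass controls the deterministic flow, and the noise is a perturbation because it decays or is small. Here we must first show that the noise injects only a finite amount of energy. By \eqref{eq:energy}, the rate of injection is
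\[
h(t):=\|u(t)\nabla V\|_2^2\lesssim1 .
\]
For $R\ge1$, define the local energy
\[
D_R(t):=\int\Big(\frac{|\nabla u|^2}{\jb{x/R}^3}+\frac{|u|^2}{R^2\jb{x/R}^7}+\frac{\nu|u|^{p+1}}{\jb{x/R}}\Big)dx .
\]
It satisfies $\cK(\chi_Ru)\lesssim D_R$. Fix $T<\infty$ and set
\begin{equation}\label{eq:m}
m:=1+\E\int_0^TD_1(t)\,dt<\infty .
\end{equation}
No constant below depends on $T$. Since $h+|\int\nabla V\cdot j|^2\lesssim D_1$, identity \eqref{eq:energy} and Doob's inequality give
\begin{equation}\label{eq:Em}
\E\sup_{t\le T}\|u(t)\|_{H^1}^2\lesssim m .
\end{equation}
Our main task is to prove $m\lesssim1$.

\subsection{Warm up}
The Morawetz identity has the size of a momentum, so by \eqref{eq:Em} its boundary terms cost only $\sqrt m$. We use it at all scales, in the spirit of \cite{LS,Tao08}.

\begin{lemma}\label{lem:mor}
There is a bounded, rapidly decreasing $U\ge0$, depending only on $Q,V,F,M$, such that
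\begin{equation}\label{eq:mor}
\E\int_0^TD_R\,dt\lesssim R\sqrt m+\E\int_0^T\!\!\int U\rho\,dx\,dt\lesssim R\sqrt m+m\qquad(R\ge1).
\end{equation}
In case (B), $U=0$. In all cases,
\begin{equation}\label{eq:obs}
m\lesssim\sqrt m+\E\int_0^Th\,dt .
\end{equation}
\end{lemma}

In case (B), taking $R=1$ already gives $m\lesssim\sqrt m$. In the other cases \eqref{eq:obs} is useless by itself, since a priori the last term is as large as $m$. The core of the paper is the following improvement.

\begin{proposition}\label{prop:heat}
In cases (A) and (C), for every $L\ge1$,
\[
\E\int_0^Th\,dt\le\frac CL\,m+C_L\sqrt m .
\]
\end{proposition}

Here is the idea. For $R=\sqrt m$, estimate \eqref{eq:mor} says that the energy in the ball of radius $R$ has time integral $O(m)$. Suppose that this energy obeyed the balance law \eqref{eq:energy}. Then its values at times $a$ and $a+L$ would control, in the mean, the energy injected during $[a,a+L]$. Integrating in $a$ would give $L\,\E\int h\lesssim m$.

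The difficulty is that the nonlinearity might carry the injected energy to very high frequencies, which leave the ball at once. We cannot exclude this by ordinary perturbation theory, since our only bound on the total energy is $m$ itself. The next three steps exclude it for most $a$.

\subsection{Step 1: The solution is small far from the trap}
Set
\[
g(t):=\|u(t)\|_4,\qquad g_R(t):=\|u(t)\|_{L^4(|x|>R)} .
\]
We prove an exterior form of the interaction Morawetz estimate of \cite{CKSTT04}.

\begin{lemma}\label{lem:inter}
For all $R\ge1$,
\[
\E\int_0^Tg^4\,dt\lesssim m,\qquad\E\int_0^Tg_R^4\,dt\lesssim\sqrt m+\frac mR .
\]
\end{lemma}

\subsection{Step 2: Most times are regular}
In Steps 2 and 3 we assume (A) or (C), and $I=[a,a+L]\subset[0,T]$ with $L\ge1$. For most $a$, the influence of the past on $I$ is bounded in a subcritical norm, however large the energy may be.

\begin{lemma}\label{lem:past}
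There are random variables $Y(a)\ge0$ such that, almost surely, for every $b\in I$,
\begin{equation}\label{eq:volterra}
\|g\|_{L^{20}([a,b])}\le C_L\big(1+Y(a)\big)+C\|g\|_{L^{12}([a,b])}^3 .
\end{equation}
For every $K\ge1$ they satisfy
\begin{equation}\label{eq:Y}
\int_0^{T-L}\PP\big(Y(a)>K\big)\,da\le C_L\frac mK .
\end{equation}
\end{lemma}

The proof separates the recent and the distant past, as in \cite{LS,Tao04}, and uses norms without derivatives, as in \cite{Ka}.

\subsection{Step 3: Energy balance on a time window}
Let $w=\chi_Ru$. For $\lambda\ge1$, define
\begin{align*}
\Theta_\lambda(a)&:=\lambda^2\|w(a)-P_\lambda w(a)\|_2^2+\lambda^{-2}\|\nabla P_\lambda w(a)\|_{H^1}^2,\\
\Xi(a)&:=\int_I\big(R^{-2}D_R+g_R^4\big)\,dt .
\end{align*}
We compare $w$ with the exact solution starting from $P_\lambda w(a)$, for which \eqref{eq:energy} holds. As in the argument of Bona and Smith \cite{BoSm}, an $L^2$ bound on the difference is played against an $H^2$ bound on the exact solution.

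\begin{lemma}\label{lem:window}
For all $R,\lambda\ge1$ and all $K$ sufficiently large in terms of $L$,
\begin{align*}
\E\int_Ih\,dt\le{}&C\,\E\big[D_R(a)+D_R(a+L)\big]+C_L\Big[\PP\big(Y(a)>K\big)+K^{-1}\E D_R(a)\Big]\\
&+C_{L,K}\,\E\big[\Theta_\lambda(a)+\lambda^2\,\Xi(a)\big].
\end{align*}
\end{lemma}

It is essential that the first constant does not depend on $L$. We prove Lemmas \ref{lem:mor} and \ref{lem:inter} in Section \ref{sec:mor}, and Lemmas \ref{lem:past} and \ref{lem:window} in Section \ref{sec:window}. Proposition \ref{prop:heat} and Theorem \ref{thm:main} are deduced in Section \ref{sec:end}.

\section{Proof of Lemma \ref{lem:mor}, Lemma \ref{lem:inter}}\label{sec:mor}
For the bounded fields $\bb$ used in this section, the stochastic integral in \eqref{eq:mom} has mean zero. By \eqref{eq:Em}, the expectation of the drift, integrated over $[0,T]$, is therefore $O(\|\bb\|_{L^\infty_{\omega,t,x}}\sqrt m)$.

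\begin{proof}[Proof of Lemma \ref{lem:mor}]
Take $\bb=\nabla\varphi=x/\jb{x/R}$, where $\varphi=R^2\jb{x/R}$. Then $|\bb|\le R$ and
\[
\nabla^2\varphi\ge\jb{x/R}^{-3},\qquad\Delta\varphi\simeq\jb{x/R}^{-1},\qquad-\Delta^2\varphi=15R^{-2}\jb{x/R}^{-7}.
\]
Moreover $\bb\cdot\nabla Q\le(x\cdot\nabla Q)_+$. In cases (A) and (B), this proves \eqref{eq:mor} with $U=(x\cdot\nabla Q)_+$.

In case (C) we must also bound $\int|\Pi(\rho)|\Delta\varphi$. Let $r_0\geq1$ be a dyadic number, and set
\[
U=(x\cdot\nabla Q)_++\one_{|x|\le r_0},\qquad\mu=\E\int_0^T\!\!\int U\rho,\qquad\Gamma=\sup_{R\ge1}\frac{\E\int_0^TD_R}{R\sqrt m+\mu}.
\]
We have $\Gamma<\infty$ because $D_R\le\|u\|_{H^1}^2$. Applying \eqref{eq:radial} to $\chi_ru$ gives $\int_{r/2<|x|\le r}\rho^2\lesssim D_r/r$. We sum over dyadic $r>r_0$. With constants independent of $r_0$, we get
\[
\E\int_0^TD_R\lesssim R\sqrt m+\mu+\sum_{r>r_0}\min\Big(1,\frac Rr\Big)\frac{\Gamma(r\sqrt m+\mu)}r\lesssim\Big(1+\frac\Gamma{r_0}\Big)(R\sqrt m+\mu).
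\]
Fixing $r_0$ large gives $\Gamma\lesssim1$, which is \eqref{eq:mor}.

In every case $U=0$ almost everywhere on $\{\nabla V=0\}$. For $\delta>0$, H\"older's inequality gives
\[
\int U\rho\le\delta^{-2}\|U\|_\infty\,h+\big\|\jb{x}^7U\one_{|\nabla V|<\delta}\big\|_{3/2}\,\|\jb{x}^{-7/2}u\|_6^2 .
\]
The last factor is $O(D_1)$ by Sobolev's inequality. The $L^{3/2}$ norm tends to zero with $\delta$ by dominated convergence. We insert this in \eqref{eq:mor} with $R=1$, fix $\delta$ small, and obtain \eqref{eq:obs}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:inter}]
Let $\psi=1-\chi_{R/2}$, or else let $\psi=1$ and $R=1$. It suffices to prove that in both cases
\begin{equation}\label{eq:psi}
\E\int_0^T\!\!\int\psi\rho^2\lesssim\sqrt m+\frac1R\,\E\int_0^T(D_R+D_1),
\end{equation}
since the right side is $O(\sqrt m+m/R)$ by \eqref{eq:mor}.

For $\kappa>0$, let $\varphi(z)=(|z|^2+\kappa^2)^{1/2}$. Uniformly in $\kappa$, we have $\nabla^2\varphi\ge0$ and $|\nabla^k\varphi(z)|\lesssim|z|^{1-k}$ for $k=1,2,3$. We use \eqref{eq:mom} with
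\[
\bb=\psi\,(\nabla\varphi*\rho),\qquad\partial_t\bb_k=-\psi\,(\partial_k\partial_l\varphi*j_l),\qquad|\bb|\lesssim1,
\]
and bound each part of the drift from below.

\emph{Terms with a derivative on $\psi$ or $Q$.} The derivatives of $\psi$ are supported in $|x|\le R$. Their total contribution is bounded by a constant times
\[
\frac1R\int_{|x|\le R}\big(|\nabla u|^2+|\Pi(\rho)|\big)+\frac1R\iint_{|x|\le R}\rho(x)\rho(y)\big(|x-y|^{-2}+R^{-2}\big).
\]
This is $O(D_R/R)$, by Lemma \ref{lem:coer} and Hardy's inequality centered at $y$, both applied to $\chi_Ru$. Since $\psi|\nabla Q|\lesssim R^{-1}\jb{x}^{-7}$, the term containing $\nabla Q$ is $O(D_1/R)$.

\emph{Kinetic terms.} Put
\[
A=|u(y)|\,\big|(\nabla^2\varphi(x-y))^{1/2}\nabla u(x)\big|,
\]
and let $A'$ be the same expression with $x$ and $y$ exchanged. What remains of the first two terms in \eqref{eq:mom} is at least
\[
4\iint\psi(x)(A^2-AA')=2\iint(A-A')\big(\psi(x)A-\psi(y)A'\big).
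\]
The last integrand is symmetric, so we may suppose $\sigma:=\psi(x)-\psi(y)\ge0$. It then equals
\[
\psi(y)(A-A')^2+\sigma A(A-A')\ge-\tfrac14\sigma A'^2 .
\]
If $\sigma>0$, then $|y|<R$. Also $\sigma\lesssim|x-y|/R$, so
\[
\sigma A'^2\lesssim R^{-1}\rho(x)|\nabla u(y)|^2\one_{|y|<R}.
\]
Hence the kinetic terms are at least $-CD_R/R$.

\emph{Pressure.} The term $\int\psi\,\Pi(\rho)(\Delta\varphi*\rho)$ is nonnegative in cases (A) and (B). In case (C), $\rho$ is radial, so Newton's theorem gives $\Delta\varphi*\rho\lesssim|x|^{-1}$. For any $r\ge1$, the term is then bounded in absolute value by
\[
\frac Cr\int\psi\rho^2+C\int_{|x|\le r}\frac{\psi\rho}{|x|}.
\]
The last integral vanishes if $R\ge2r$, and it is at most $C_rD_1$ by Hardy's inequality. So it is at most $C_rD_1/R$.

\emph{Main term.} The remaining term is $\int\psi\rho\,(-\Delta^2\varphi*\rho)$. The kernel $-\Delta^2\varphi=15\kappa^{-3}\jb{z/\kappa}^{-7}$ is positive with integral $8\pi$. So this term is nonnegative and tends to $8\pi\int\psi\rho^2$ as $\kappa\to0$.

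Now \eqref{eq:psi} follows from Fatou's lemma. In case (C) we fix $r$ large and absorb $Cr^{-1}\E\iint\psi\rho^2$, which is finite by Proposition \ref{prop:gwp}.
\end{proof}

\section{Proof of Lemma \ref{lem:past}, Lemma \ref{lem:window}}\label{sec:window}

\subsection{The influence of the past}
\begin{proof}[Proof of Lemma \ref{lem:past}]
Let $G=-iF(u)-(iQ+\frac12V^2)u$, so that
\begin{equation}\label{eq:duhamel}
u(t)=e^{it\Delta}u_0+\int_0^te^{i(t-s)\Delta}G\,ds-i\int_0^te^{i(t-s)\Delta}Vu\,dB_s .
\end{equation}
We have $\|u\|_r\lesssim1+g$ for $2\le r\le4$. Hence \eqref{eq:F} gives
\[
\|G\|_{8/7}+\|G\|_{4/3}\lesssim1+g^3 .
\]
Write $t^-=\max(t-1,0)$ and
\[
Z_1(t)=\int_0^{t^-}e^{i(t-s)\Delta}Vu\,dB_s,\qquad Z_2(t)=\int_{t^-}^te^{i(t-s)\Delta}Vu\,dB_s .
\]
The parts over $[0,t^-]$ of the two integrals in \eqref{eq:duhamel} add up to
\[
\Phi(t)=e^{i(t-t^-)\Delta}u(t^-)-e^{it\Delta}u_0 .
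\]
Thus $\|\Phi\|_4\le\|\Phi\|_2+\|\Phi\|_8\le2M+\|\Phi\|_8$. We use the dispersive estimate in $L^8$ on $[0,t^-]$ and in $L^4$ on $[t^-,t]$. With $k(t)=\min(t^{-3/4},t^{-9/8})$, this gives, for almost every $t$,
\begin{equation}\label{eq:g}
g(t)\lesssim1+\|e^{it\Delta}u_0\|_4+\|Z_1(t)\|_8+\|Z_2(t)\|_{H^1}+\int_0^tk(t-s)g(s)^3\,ds .
\end{equation}
The kernel $k$ is decreasing and belongs to $L^1\cap L^{5/4}(0,\infty)$. For $t\ge a$, the part of the last integral over $[0,a]$ is at most
\[
H(a):=\int_0^ak(a-s)g(s)^3\,ds .
\]
Define
\[
Y(a)=\|e^{it\Delta}u_0\|_{L^{20}(I;L^4)}+\|Z_1\|_{L^{20}(I;L^8)}+\|Z_2\|_{L^\infty(I;H^1)}+H(a).
\]
Then \eqref{eq:volterra} follows from \eqref{eq:g} and Young's inequality $L^{5/4}*L^4\subset L^{20}$.

It remains to estimate the four terms of $Y$. The free solution is bounded in $L^{8/3}_tL^4_x\cap L^\infty_tL^4_x$, so $\int_0^\infty\|e^{it\Delta}u_0\|_4^{20}\,dt\lesssim1$. Since $\|Vu\|_{8/7}^2\lesssim\min(1,D_1)$, Burkholder's inequality gives
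\[
\E\|Z_1(t)\|_8^{20}\lesssim\E\Big(\int_0^{t^-}\frac{\|Vu(s)\|_{8/7}^2}{(t-s)^{9/4}}\,ds\Big)^{10}\lesssim\E\int_0^{t^-}\frac{D_1(s)}{(t-s)^{9/4}}\,ds .
\]
Doob's inequality for the $H^1$-valued martingale $\int_{a^-}^te^{-is\Delta}Vu\,dB_s$ gives
\[
\E\|Z_2\|_{L^\infty(I;H^1)}^2\lesssim\E\int_{a^-}^{a+L}D_1\,ds .
\]
Lastly, $\E\int_0^TH^{4/3}\,da\lesssim\E\int_0^Tg^4\lesssim m$, by Young's inequality and Lemma \ref{lem:inter}. So the four terms, raised to the powers $20,20,2,\frac43$ respectively, have integral at most $C_Lm$ over $(\omega,a)$. Chebyshev's inequality yields \eqref{eq:Y}.
\end{proof}

\subsection{A linear estimate}
\begin{lemma}\label{lem:lin}
Let $\tau$ be a stopping time with values in $I=[a,a+L]$. Let $y$ be an adapted, possibly vector-valued, process with paths in $C(I;L^2)\cap S(I)$ which solves $dy=(i\Delta y+\alpha)\,dt+\beta\,dB_t$. Suppose that $\Lambda$ is a constant, $\zeta$ is a random variable, and
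\[
\|\beta\|_2\le\Lambda\|y\|_2,\qquad\|\alpha\|_{N(J)}\le\Lambda|J|^{1/10}\|y\|_{S(J)}+\zeta
\]
for all intervals $J\subset[a,\tau]$ with $|J|\le1$. Then
\[
\E\|y\|_{S([a,\tau])}^2\lesssim_{\Lambda,L}\E\|y(a)\|_2^2+\E\zeta^2 .
\]
\end{lemma}

\begin{proof}
We may assume that the right side is finite. By stopping when $\|y\|_{S([a,t])}$ reaches $n$, and letting $n\to\infty$ at the end, we may assume the same of the left side. For $0<\eta\le1$, let
\[
J_k=[a+k\eta,a+(k+1)\eta]\cap[a,\tau],\qquad x_k=\E\|y\|_{S(J_k)}^2,\qquad x_{-1}=\E\|y(a)\|_2^2,
\]
where the norm on an empty interval is zero. Lemma \ref{lem:str} gives
\[
x_k\le Cx_{k-1}+C\Lambda^2(\eta^{1/5}+\eta)x_k+C\E\zeta^2 .
\]
Choose $\eta$ so that the middle term can be absorbed, and iterate.
\end{proof}

\subsection{Concluding the proof of Lemma \ref{lem:window}}
Write $b=a+L$, $\Xi=\Xi(a)$ and
\[
\mathcal R=\E\big[\Theta_\lambda(a)+\lambda^2\,\Xi\big],\qquad\Omega_0=\{D_R(a)\le L\}\in\mathcal F_a .
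\]
Let $v$ solve the equation in \eqref{eq:snls} on $I$, with the same Brownian motion, and set
\[
v(a)=\one_{\Omega_0}P_\lambda w(a),\qquad y=\one_{\Omega_0}w-v .
\]
Outside $\Omega_0$ we have $v=y=0$. Also $\|v\|_2\le M$, $v$ is radial in case (C), and
\[
\cK(v(a))\lesssim\one_{\Omega_0}D_R(a)\le L .
\]
We take $K\geq1$ so large in terms of $L$ that $\|\nabla v(a)\|_2<K$.

\smallskip
\emph{1. The energy of $v$.} By \eqref{eq:energy}, the continuity equation and Hardy's inequality, the drift and the diffusion coefficient of $\cE_+(v)$ are both $O(\|\nabla v\|_2^2)$. By Lemma \ref{lem:coer} they are $O(\cE_+(v))$. The inequalities of Doob and Gronwall then give
\begin{equation}\label{eq:K2}
\E\sup_I\cK(v)^2\le C_L\,\E\,\cK(v(a))^2\le C_L\,\E D_R(a).
\end{equation}

\smallskip
\emph{2. Stability in $L^2$.} Let $K'=K'(L,K)\ge1$ be a number to be fixed in part 4, and define
\[
\tau=\inf\big\{t\in I:\ \|\nabla v(t)\|_2\ge K\ \text{ or }\ \|g\|_{L^{20}([a,t])}\ge K'\big\}\wedge b .
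\]
On $[a,\tau]$ we have $\|v\|_4\lesssim K$. The process $y$ solves $dy=(i\Delta y+\alpha)\,dt-iVy\,dB_t$, where on $\Omega_0$
\begin{align*}
\alpha={}&-(iQ+\tfrac12V^2)y-i\big(F(w)-F(v)\big)\\
&-i\big(\chi_RF(u)-F(w)\big)-i\big(2\nabla\chi_R\cdot\nabla u+u\Delta\chi_R\big).
\end{align*}
Let $J\subset[a,\tau]$ with $|J|\le1$. By \eqref{eq:F}, the first line is $O((1+|u|^2+|v|^2)|y|)$. Its norm in $L^1_tL^2_x+L^{8/5}_tL^{4/3}_x$ is at most
\[
C\big(|J|+\|g\|_{L^8(J)}^2+\|v\|_{L^8(J;L^4)}^2\big)\|y\|_{S(J)}\le C_{L,K}|J|^{3/20}\|y\|_{S(J)} .
\]
The term $\chi_RF(u)-F(w)$ is $O((|u|^2+|u|^3)\one_{|x|>R})$. Its norm in the same space is at most
\[
C\|g_R\|_{L^4(J)}^2\big(1+\|g\|_{L^8(J)}\big)\le C_{L,K}\,\Xi^{1/2}.
\]
The last term has $L^2_x$ norm $O(R^{-1}D_R^{1/2})$, so its $L^1_tL^2_x$ norm is $O(\Xi^{1/2})$. Lemma \ref{lem:lin} now gives
\begin{equation}\label{eq:L2}
\lambda^2\,\E\|y\|_{S([a,\tau])}^2\le C_{L,K}\mathcal R .
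\end{equation}

\smallskip
\emph{3. An $H^2$ bound for $v$.} Let $\partial^\epsilon$ be the vector of difference quotients with step $\epsilon\in(0,1)$ in the coordinate directions $e_l$. We apply Lemma \ref{lem:lin} to $z=(\nabla v,\partial^\epsilon\nabla v)$, whose paths lie in $C(I;L^2)\cap S(I)$.

For $\phi\in\{Q,V,V^2\}$, the product rule and $\|v\|_6\lesssim\|\nabla v\|_2$ give
\[
\|\nabla(\phi v)\|_2+\|\partial^\epsilon\nabla(\phi v)\|_2\lesssim\|z\|_2 .
\]
With $v_*=|v|+\sum_l|v(\cdot+\epsilon e_l)|$, the bounds \eqref{eq:F} give
\[
|\nabla F(v)|+|\partial^\epsilon\nabla F(v)|\lesssim(1+v_*^2)|z|+(1+v_*)|\partial^\epsilon v||\nabla v| .
\]
Since $W^{1,4}\subset L^\infty$, we have $\|\partial^\epsilon v\|_4+\|\partial^\epsilon v\|_\infty\lesssim\|z\|_4$. Therefore, on $[a,\tau]$,
\[
\big\|v_*^2z\big\|_{4/3}+\big\|(1+v_*)|\partial^\epsilon v||\nabla v|\big\|_{4/3}\lesssim K^2\|z\|_4 .
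\]
It follows that the drift of $z$, apart from $i\Delta z$, has $N(J)$ norm $O(K^2|J|^{1/4}\|z\|_{S(J)})$. Lemma \ref{lem:lin} applies with $\zeta=0$, uniformly in $\epsilon$. Letting $\epsilon\to0$ and using Fatou's lemma, we obtain
\begin{equation}\label{eq:H2}
\lambda^{-2}\,\E\|\nabla v(\tau)\|_{H^1}^2\le C_{L,K}\lambda^{-2}\,\E\|\nabla v(a)\|_{H^1}^2\le C_{L,K}\mathcal R .
\end{equation}

\smallskip
\emph{4. Early stopping is unlikely.} Let
\[
\Omega_1=\Omega_0\cap\{\tau=b\},\qquad\Omega_2=\Omega_0\cap\{\tau<b\}.
\]
On $\Omega_0$, for $t\in[a,\tau]$, we have $g\le CK+\|y\|_4+g_R$. So $\gamma=(g-CK)_+$ satisfies
\[
\|\gamma\|_{L^2([a,\tau])}\le C_L\big(\|y\|_{S([a,\tau])}+\Xi^{1/4}\big),\qquad\|\gamma\|_{L^{20}([a,\tau])}\le K' .
\]
We combine $\|\gamma\|_{L^{12}}\le\|\gamma\|_{L^2}^{2/27}\|\gamma\|_{L^{20}}^{25/27}$ with \eqref{eq:volterra}. On $\Omega_0\cap\{Y(a)\le K\}$ this gives
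\[
\|g\|_{L^{20}([a,\tau])}\le C_L'K^3+C_L'K'^3\big(\|y\|_{S([a,\tau])}+\Xi^{1/4}\big)^{2/9},
\]
where $C_L'\geq1$ does not depend on $K$ or $K'$.

Fix $K'=2C_L'K^3$. There is $\delta=\delta(L,K)>0$ such that the right side is less than $K'$ whenever $\|y\|_{S([a,\tau])}\le\delta$ and $\Xi\le\delta$. Hence on $\Omega_2$ at least one of the following holds:
\[
Y(a)>K,\qquad\sup_I\|\nabla v\|_2\ge K,\qquad\|y\|_{S([a,\tau])}>\delta,\qquad\Xi>\delta .
\]
By \eqref{eq:K2}, \eqref{eq:L2} and $\lambda\ge1$,
\begin{equation}\label{eq:bad}
\PP(\Omega_2)\le\PP\big(Y(a)>K\big)+C_LK^{-4}\,\E D_R(a)+C_{L,K}\mathcal R .
\end{equation}

\smallskip
\emph{5. The final energy.} Since $p\le3$, the Gagliardo--Nirenberg inequality gives, on $[a,\tau]$,
\[
\|v\|_{2p}^p\lesssim\|\nabla v\|_2^{3(p-1)/2}\le K^2\|\nabla v\|_2 .
\]
The functional $\cK$ is convex, with gradient $-2\Delta v+\nu(p+1)|v|^{p-1}v$ at $v$. So on $\Omega_1$, at time $b=\tau$,
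\[
\cK(v)\le\cK(w)+C_K\|\nabla v\|_{H^1}\|y\|_2 .
\]
By \eqref{eq:L2}, \eqref{eq:H2} and the Cauchy--Schwarz inequality, the last term has expectation at most $C_{L,K}\mathcal R$ over $\Omega_1$. On $\Omega_2$ we use \eqref{eq:K2}:
\[
\E\big[\one_{\Omega_2}\cK(v(b))\big]\le\big(C_L\,\PP(\Omega_2)\,\E D_R(a)\big)^{1/2}\le\E D_R(a)+C_L\PP(\Omega_2).
\]
The energy identity \eqref{eq:energy} for $v$, together with $|\cE|\lesssim\cK$, now yields
\begin{equation}\label{eq:hv}
\begin{aligned}
\E\int_I\|v\nabla V\|_2^2\,dt&=\E\,\cE(v(b))-\E\,\cE(v(a))\\
&\le C\,\E\big[D_R(a)+D_R(b)\big]+C_L\PP(\Omega_2)+C_{L,K}\mathcal R .
\end{aligned}
\end{equation}

\smallskip
\emph{6. Return to $u$.} On $\Omega_1$ we have $u=v+y+(1-\chi_R)u$. Since $\nabla V$ decays rapidly,
\[
\int_Ih\,dt\lesssim\int_I\|v\nabla V\|_2^2\,dt+L\|y\|_{S([a,\tau])}^2+\Xi\qquad\text{on }\Omega_1 .
\]
Elsewhere we use $\int_Ih\lesssim L$. Chebyshev's inequality gives $L\,\PP(\Omega_0^c)\le\E D_R(a)$. Hence, by \eqref{eq:L2}, the right side of \eqref{eq:hv} also bounds $\E\int_Ih$, after enlarging the constants. Inserting \eqref{eq:bad} completes the proof.\qed

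\section{Proof of Proposition \ref{prop:heat} and the derivation of scattering}\label{sec:end}

\begin{proof}[Proof of Proposition \ref{prop:heat}]
Since $h\lesssim1$, we may assume $T\ge2L$. Choose the deterministic radius $R=\sqrt m$. Lemmas \ref{lem:mor} and \ref{lem:inter} give
\[
\E\int_0^TD_R\,dt\lesssim m,\qquad\int_0^{T-L}\E\,\Xi(a)\,da\lesssim L\sqrt m .
\]
For every $\xi\in\R^3$,
\[
\sum_{\lambda=1,2,4,\dots}\Big(\lambda^2\one_{\lambda<|\xi|}+\lambda^{-2}|\xi|^2\jb{\xi}^2\one_{|\xi|\le2\lambda}\Big)\lesssim|\xi|^2 .
\]
By Plancherel's theorem, $\sum_\lambda\Theta_\lambda(a)\lesssim\|\nabla w(a)\|_2^2\lesssim D_R(a)$. So for each integer $n\ge1$ there is a deterministic $\lambda\in[1,2^n]$ with
\[
\int_0^T\E\,\Theta_\lambda(a)\,da\lesssim\frac mn .
\]
We integrate Lemma \ref{lem:window} over $a\in[0,T-L]$. Each $t\in[L,T-L]$ lies in $I$ for a set of $a$ of measure $L$. Using $h\lesssim1$ and \eqref{eq:Y}, we find
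\[
L\,\E\int_0^Th\,dt\le CL^2+Cm+C_L\frac mK+C_{L,K}\Big(\frac mn+4^n\sqrt m\Big).
\]
Choose $K$ large in terms of $L$, and then $n$ large in terms of $L$ and $K$. The right side is then at most $(C+2)m+C_L\sqrt m$. Dividing by $L$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In case (B), estimate \eqref{eq:mor} gives $m\lesssim\sqrt m$. In cases (A) and (C), the same bound follows from \eqref{eq:obs} and Proposition \ref{prop:heat}, with $L$ large and fixed. Thus $m\lesssim1$ uniformly in $T$. Together with \eqref{eq:Em} and Lemma \ref{lem:inter}, this proves \eqref{eq:bound}.

For integers $n\ge0$ and $t\ge n$, write
\begin{equation}\label{eq:late}
u(t)=e^{i(t-n)\Delta}u(n)-i\int_n^te^{i(t-s)\Delta}F(u)\,ds+z_n(t),
\end{equation}
where
\[
z_n(t)=-\int_n^te^{i(t-s)\Delta}\big(iQ+\tfrac12V^2\big)u\,ds-i\int_n^te^{i(t-s)\Delta}Vu\,dB_s .
\]
We have
\begin{equation}\label{eq:loc}
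\big\|(iQ+\tfrac12V^2)u\big\|_{W^{1,6/5}}^2+\|Vu\|_{H^1}^2\lesssim D_1 .
\end{equation}
By Lemma \ref{lem:str} and \eqref{eq:bound},
\[
\E\|z_n\|_{S^1([n,\infty))}^2\lesssim\E\int_n^\infty D_1\,dt\xrightarrow{n\to\infty}0 .
\]
So, almost surely, every $z_n$ lies in $S^1([n,\infty))$ and
\[
\liminf_{n\to\infty}\|z_n\|_{S^1([n,\infty))}=0,\qquad A:=\sup_t\|u(t)\|_{H^1}<\infty,\qquad u\in L^4_{t,x}.
\]
Fix such an $\omega$. We claim that $F(u)\in N^1([0,\infty))$.

In case (C), $u\in L^4_tL^4_x\cap L^\infty_tL^4_x\subset L^8_tL^4_x$, and
\[
\|F(u)\|_{N^1(J)}\lesssim\|u\|_{L^8(J;L^4)}^2\|u\|_{S^1(J)} .
\]
Take $n$ so large that the $L^8_tL^4_x$ norm on $[n,\infty)$ is small. Then \eqref{eq:late} bounds $\|u\|_{S^1([n,t])}$ uniformly in $t$, and the claim follows.

In cases (A) and (B) we argue as in the modified stability result of \cite{FZ}. Let $X=L^{10/3}_tW^{1,10/3}_x\cap L^{10}_{t,x}$. Then $S^1\subset X\subset L^{5(p-1)/2}_{t,x}$. Since $p\geq2$, H\"older's inequality gives
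\begin{equation}\label{eq:lip}
\|F(v_1)-F(v_2)\|_{L^{10/7}_tW^{1,10/7}_x}\lesssim\big(\|v_1\|_X+\|v_2\|_X\big)^{p-1}\|v_1-v_2\|_X .
\end{equation}
Let $\tilde u$ be the solution in Theorem \ref{thm:det} with $\tilde u(n)=u(n)$. Split $[n,\infty)$ into consecutive intervals $J_1,\dots,J_\ell$ with $\|\tilde u\|_{X(J_k)}\le\eta$. Here $\ell\le C(A,\eta)$, independently of $n$. Put
\[
\epsilon=\|z_n\|_{S^1([n,\infty))},\qquad x_k=\|u-\tilde u\|_{X(J_k\cap[n,t])}.
\]
By \eqref{eq:late} and \eqref{eq:lip},
\[
x_k\le C\epsilon+C\sum_{l\le k}(\eta+x_l)^{p-1}x_l .
\]
Fix $\eta$ with $C(2\eta)^{p-1}\le\frac12$. As long as all $x_l\le\eta$, induction gives $x_k\le2^kC\epsilon$. Choose $n$ so that $2^\ell C\epsilon<\eta$. By continuity in $t$, the bound then holds for all $t\ge n$. Thus $u\in X([n,\infty))$, and the claim follows from \eqref{eq:lip}.

The claim and \eqref{eq:late} with $n=0$ show that $u\in S^1([0,\infty))$ almost surely. Finally,
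\[
e^{-it\Delta}u(t)=u_0-\int_0^te^{-is\Delta}\big(iF(u)+iQu+\tfrac12V^2u\big)\,ds-i\int_0^te^{-is\Delta}Vu\,dB_s .
\]
The first integral converges in $H^1$ almost surely, by the claim, \eqref{eq:loc} and Lemma \ref{lem:str}. The second is a martingale bounded in $L^2_\omega H^1_x$, by \eqref{eq:loc} and \eqref{eq:bound}, so it also converges almost surely. This defines $u^+$ and proves the almost sure convergence in \eqref{eq:scatter}. Since $\E\sup_t\|u\|_{H^1}^2<\infty$, dominated convergence gives the convergence in $L^2_\omega$.
\end{proof}

\end{document}
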